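\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lip}{Lip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{examp}{Example}

\title{Expansive dynamical systems as hyperbolic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\begin{abstract}
We prove that every expansive homeomorphism of a compact metric space is conjugate to a hyperbolic set of a quadratic polynomial automorphism. Smale spaces are realized as locally maximal sets, transitive Smale spaces as basic sets of Axiom~A diffeomorphisms of spheres, and expanding coverings as repellers of quadratic endomorphisms of complex projective spaces. We also prove that every expansive flow without fixed points is orbit equivalent to a hyperbolic set of a polynomial vector field. This applies to the geodesic flow of every non-elementary torsion-free hyperbolic group.
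\end{abstract}

\section{Introduction}

A hyperbolic set of a diffeomorphism is expansive, and a locally maximal one also has the shadowing property. Much of the theory depends only on these two properties. It has therefore been developed for expansive homeomorphisms, Smale spaces and expanding coverings of arbitrary compact metric spaces. Many examples, such as limit dynamical systems of self-similar groups and geodesic flows of hyperbolic groups, come with no smooth structure.

The aim of this paper is to show that, up to conjugacy, the abstract classes coincide with the smooth ones. Moreover, polynomial maps of degree two are enough to produce all of them.

\begin{theorem}\label{th:main}
A homeomorphism $f$ of a compact metric space is expansive if and only if it is topologically conjugate to the restriction of a diffeomorphism $F$ to a hyperbolic set $\Lambda$.

One can take for $F$ a polynomial automorphism of $\R^M$ with rational coefficients and Jacobian $1$ such that $F$ and $F^{-1}$ have degree at most two. The set $\Lambda$ is locally maximal in $\R^M$, or equivalently in $\C^M$, if and only if $f$ is a Smale space.
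\end{theorem}

This gives an intrinsic description of the basic sets in Smale's spectral decomposition.

\begin{theorem}\label{th:axiomA}
A homeomorphism is conjugate to a basic set of an Axiom~A diffeomorphism of a closed manifold if and only if it is a topologically transitive Smale space. The manifold can be chosen to be a sphere, and the diffeomorphism to have no cycles.
\end{theorem}

The one-sided version says that holomorphic dynamics in several variables contains every expanding system.

\begin{theorem}\label{th:onesided}
A continuous self-map $f$ of a compact metric space is positively expansive if and only if it is conjugate to an expanding set of a holomorphic endomorphism of some $\CP^M$ of algebraic degree two. This set is a repeller if and only if $f$ is open.
\end{theorem}

\begin{theorem}\label{th:flows}
Every expansive flow without fixed points on a compact metric space is orbit equivalent to the restriction of the flow of a polynomial vector field on some $\R^M$ to a hyperbolic set.
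\end{theorem}

In particular, the geodesic flow of a non-elementary torsion-free hyperbolic group is orbit equivalent to a locally maximal hyperbolic set of a smooth flow (Corollary~\ref{cor:groups}). No linear representation of the group is needed.

Several consequences of smoothness have long been known for the abstract systems. Ma\~n\'e~\cite{mane} proved that a space with an expansive homeomorphism is finite-dimensional. Metrics in which the dynamics is hyperbolic were constructed by Reddy~\cite{reddy} for positively expansive maps, by Fried~\cite{fried83} for Smale spaces, and by Fathi~\cite{fathi89} for all expansive homeomorphisms.

Smooth realizations were known for particular classes. These include subshifts, Williams' solenoids~\cite{williams}, and flows of projective Anosov subgroups~\cite{dms}. Certain pseudo-Anosov maps are known to map to toral automorphisms, almost everywhere injectively~\cite{fathi88,bk}. We know of no earlier general realization theorem, even for Smale spaces or expanding coverings.

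Our starting point is Nekrashevych's theory of combinatorial models~\cite{nek:models} and the related work of Ishii and Smillie~\cite{is}. There an expanding covering is recovered from a correspondence $f,\iota:\M_1\to\M$ of polyhedra, with $f$ a covering and $\iota$ a contraction. Orbits are the solutions of $x_n=f^{-1}(\iota(x_{n+1}))$, and the contraction principle makes them rigid. The models of~\cite{nek:models} are built from the iterated monodromy group, and are refined in~\cite{nek:dim,nek:polytopal}.

We let $x_n$ depend on finitely many terms on both sides of it, and use no group. Every expansive system has such a model (Theorem~\ref{th:existence}). The main point is to work in the maximum norm, where McShane's extension formula~\cite{mcshane} loses no factor depending on the number of terms. A contracting equation survives small perturbations. We perturb it until it is polynomial and can be solved for its first and last terms, and it then defines an automorphism. For Smale spaces we also get finite polyhedral models (Theorem~\ref{th:polyhedral}).

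Finding orbits of a given map from a contracting equation is the method of the anti-integrable limit of Aubry and Abramovici~\cite{aa}. Deducing hyperbolicity from the linearized equation goes back to Mather~\cite{mather}; see also~\cite{amb}. Here these ideas are used in the opposite direction, to construct the map from its orbits.

The paper is organized as follows. Section~\ref{s:overview} recalls definitions and classical facts. Section~\ref{s:models} introduces contracting models and constructs them. Theorems~\ref{th:main}--\ref{th:onesided} are proved in Section~\ref{s:quadratic}, and Theorem~\ref{th:flows} in Section~\ref{s:flows}. The last section contains examples.

\section{Expansive systems and hyperbolic sets}\label{s:overview}

Throughout, $(\X,d)$ is a compact metric space.

\begin{defi}
A homeomorphism $f$ of $\X$ is \emph{expansive} if there is $e>0$ such that for all $x\ne y$ we have $d(f^nx,f^ny)\ge e$ for some $n\in\Z$. A continuous map is \emph{positively expansive} if the same holds with $n\ge0$.
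\end{defi}

A \emph{$\delta$-pseudo-orbit} is a sequence $(x_n)_{n\in\Z}$ with $d(fx_n,x_{n+1})\le\delta$ for all $n$. A homeomorphism has the \emph{shadowing property} if for every $\eps>0$ there is $\delta>0$ such that every $\delta$-pseudo-orbit stays within $\eps$ of an orbit. A \emph{Smale space} is an expansive homeomorphism with the shadowing property. This is equivalent to Ruelle's definition~\cite{ruelle}; see~\cite{ombach}.

A compact invariant set $\Lambda$ of a diffeomorphism $F$ is \emph{hyperbolic} if the tangent spaces over $\Lambda$ split invariantly as $E^s\oplus E^u$, where $DF^n|_{E^s}$ and $DF^{-n}|_{E^u}$ decay uniformly exponentially. It is \emph{locally maximal} if it contains every orbit that stays in some fixed neighborhood of it. The following is classical; see~\cite[Chapter~18]{kh}.

\begin{proposition}\label{pr:classical}
Let $\Lambda$ be a hyperbolic set of $F$. There is $e>0$ such that two orbits that stay within $e$ of $\Lambda$ and of each other coincide. For every $\eps>0$ there is $\delta>0$ such that every $\delta$-pseudo-orbit in $\Lambda$ stays within $\eps$ of an orbit of $F$. Consequently, $F|_\Lambda$ is expansive, and $\Lambda$ is locally maximal if and only if $F|_\Lambda$ has the shadowing property.
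\end{proposition}

A compact set $\Lambda$ with $F(\Lambda)\subset\Lambda$ is an \emph{expanding set} of a smooth map $F$ if $\|DF\,v\|\ge\lambda\|v\|$ over $\Lambda$, for some norm and some $\lambda>1$. It is a \emph{repeller} if it contains every forward orbit that stays in some fixed neighborhood of it.

\begin{defi}[\cite{bw}]
A flow $(x,t)\mapsto x\cdot t$ on $\X$ is \emph{expansive} if for every $a>0$ there is $e>0$ with the following property. If $\beta:\R\to\R$ is continuous, $\beta(0)=0$, and $d(x\cdot t,y\cdot\beta(t))<e$ for all $t$, then $y=x\cdot s$ with $|s|<a$.
\end{defi}

An \emph{orbit equivalence} is a homeomorphism mapping orbits onto orbits and preserving their direction. For hyperbolic sets of flows we refer to~\cite{fh}.

\section{Contracting models}\label{s:models}

\subsection{Definition}

In this section and the next, $|\cdot|$ is the maximum norm, and $B(p,\rho)$ is a closed ball.

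We treat two cases together. For a homeomorphism, sequences are indexed by $\Z$, and $J=\{-r,\dots,r\}$. For a continuous map, they are indexed by $n\ge0$, and $J=\{0,\dots,r\}$. The \emph{$n$th window} of a sequence $z$ in $\R^N$ is
\[z[n]=(z_{n+j})_{j\in J}\in(\R^N)^J.\]
Given a continuous map $\phi:\X\to\R^N$, put
\[w^x_n=\phi(f^nx),\qquad K=\{w^x[0]:x\in\X\}.\]
The set $K$ is compact and contains all windows of all the sequences $w^x$.

\begin{defi}\label{def:model}
A \emph{contracting model} of $f$ consists of $\phi$, $J$, and a map $\Phi:\bigcup_{k\in K}B(k,4)\to\R^N$ such that
\begin{enumerate}
\item $\sup_n|w^x_n-w^y_n|\ge3$ for all $x\ne y$;
\item $\Phi$ is $\frac12$-Lipschitz on each ball $B(k,4)$, $k\in K$;
\item $|\Phi(k)-k_0|\le\frac12$ for all $k\in K$.
\end{enumerate}
A \emph{solution} of the model is a sequence $z$ such that $z_n=\Phi(z[n])$ for all $n$.
\end{defi}

The map $\Phi$ contracts only locally, so there can be many solutions.

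\begin{examp}
The H\'enon recurrence $z_{n-1}+z_{n+1}=z_n^2-c$ can be written as $z_n=\pm\sqrt{c+z_{n-1}+z_{n+1}}$, where the sign is that of $z_n$. For large $c$ the right-hand side is a strong local contraction near the horseshoe. It depends on $z_n$ only through the choice of a branch. The equation $x_n=f^{-1}(\iota(x_{n+1}))$ of a contracting topological automaton~\cite{nek:models} is a one-sided equation of the same kind.
\end{examp}

\subsection{Solutions}

\begin{lemma}\label{l:local}
Suppose that two solutions $z,z'$ are both within $4$ of $w^x$ at all indices $n$ with $|n|\le kr$. Then $|z_0-z_0'|\le2^{3-k}$.
\end{lemma}

\begin{proof}
Let $m_j$ be the maximum of $|z_n-z_n'|$ over $|n|\le jr$. Then $m_k\le8$, and condition~(2) gives $m_j\le m_{j+1}/2$ for $j<k$.
\end{proof}

\begin{proposition}\label{pr:embedding}
For every $x\in\X$ there is a solution $h(x)$ with $\sup_n|h(x)_n-w^x_n|\le1$. It is the only solution within $4$ of $w^x$. The map $h$ is a homeomorphism onto its image in the product topology, and it conjugates $f$ to the shift.
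\end{proposition}

\begin{proof}
By (2) and (3), the map $z\mapsto(\Phi(z[n]))_n$ is a contraction of the unit ball around $w^x$ in the supremum norm into itself. This gives $h(x)$. Uniqueness follows from Lemma~\ref{l:local} applied at every index, and equivariance follows from uniqueness.

If $y$ is close enough to $x$, then $h(y)$ is within $2$ of $w^x$ for $|n|\le kr$, where $k$ is as large as we wish. So $h$ is continuous by Lemma~\ref{l:local}. If $h(x)=h(y)$, then $w^x$ and $w^y$ are within $2$ of each other, and $x=y$ by (1).
\end{proof}

\subsection{Existence of models}

\begin{theorem}\label{th:existence}
Every expansive homeomorphism and every positively expansive map has a contracting model satisfying \textup{(2)} and \textup{(3)} with $\frac14$ in place of $\frac12$. The map $\Phi$ can be chosen to be polynomial, or to be piecewise affine, with rational coefficients.
\end{theorem}

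\begin{proof}
Let $e$ be an expansivity constant, and let $a_1,\dots,a_N$ be an $e/4$-dense subset of $\X$. Put $\phi(x)=\frac{200}{e}(d(x,a_i))_{i}$. If $d(x,y)\ge e$, then $|\phi(x)-\phi(y)|\ge100$. Hence $\sup_n|w^x_n-w^y_n|\ge100$ for all $x\ne y$.

There is $r\ge1$ such that
\begin{equation}\label{eq:osc}
k,k'\in K,\quad|k-k'|\le50\quad\Longrightarrow\quad|k_0-k_0'|\le1/8.
\end{equation}
Otherwise a limit of counterexamples, as $r\to\infty$, would give points $x\ne y$ with $\sup_n|w^x_n-w^y_n|\le50$.

For $p$ with $\dist(p,K)<6$, define the $i$th coordinate of $\Phi_0(p)$ by
\[\Phi_0^i(p)=\min\left\{k_0^i+\tfrac18|p-k|\;:\;k\in K,\ |p-k|\le25\right\}.\]
By \eqref{eq:osc}, the numbers $k_0^i$ occurring here differ by at most $1/8$. So $|\Phi_0(k)-k_0|\le1/8$ on $K$. Comparison with a point of $K$ within $6$ of $p$ also shows that every minimizer satisfies $|p-k|\le7$.

If $p$ and $p'$ lie in one ball of radius $5$ centered in $K$, then a minimizer for $p$ is admissible for $p'$. Hence $\Phi^i_0(p')\le\Phi^i_0(p)+|p-p'|/8$. Thus $\Phi_0$ is $\frac18$-Lipschitz on each such ball.

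Convolution with a narrow bump function preserves this Lipschitz bound on the balls of radius $4$, and changes $\Phi_0$ arbitrarily little. The resulting smooth map can be approximated on the compact union of these balls, in the $C^1$ norm, by polynomials with rational coefficients. It can also be approximated, together with its first derivatives, by piecewise affine interpolations with rational values on fine standard triangulations of a cubical grid. The balls are convex, so bounds on derivatives give the required Lipschitz bounds.
\end{proof}

\subsection{Polyhedral models of Smale spaces}

\begin{theorem}\label{th:polyhedral}
For every Smale space $(\X,f)$ there are compact rational polyhedra $\M_1,\M$ and piecewise affine maps $\pi_-,\pi_+:\M_1\to\M$ such that $f$ is conjugate to the shift on
\[\{(p_n)\in\M_1^{\Z}\;:\;\pi_+(p_n)=\pi_-(p_{n+1})\text{ for all }n\}.\]
In particular, $\X$ is the inverse limit of the polyhedra of finite sequences satisfying this rule.
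\end{theorem}

\begin{proof}
Take a piecewise affine model, an integer $R\ge r$, and $0<\delta\le1$. Let $P\subset(\R^N)^{2R+1}$ be a finite union of rational cubes that contains the set $\{(h(x)_j)_{|j|\le R}:x\in\X\}$ and lies in its $\delta$-neighborhood.

Let $z$ be a solution all of whose windows of radius $R$ lie in $P$. Choose $x_n\in\X$ with $|z_{n+j}-h(x_n)_j|\le\delta$ for $|j|\le R$. Then $h(fx_n)$ and $h(x_{n+1})$ differ by at most $2\delta$ at the indices $|j|<R$. Since $h^{-1}$ is uniformly continuous, $(x_n)$ is an arbitrarily fine pseudo-orbit when $R$ is large and $\delta$ is small.

By shadowing, there is then $x$ with $|\phi(x_n)-w^x_n|\le1$ for all $n$. So $z$ is within $3$ of $w^x$, and $z=h(x)$.

Let $\M_1$ be the set of $p\in P$ satisfying $p_0=\Phi((p_j)_{j\in J})$. Let $\pi_+$ and $\pi_-$ delete the first and the last entry, respectively, and let $\M$ be the union of their images. The sequences in the statement are the sequences of windows of the solutions $h(x)$.
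\end{proof}

\section{Realization by quadratic maps}\label{s:quadratic}

\subsection{Reduction of the degree}

Take a polynomial model with constants $\frac14$. We lower its degree by introducing a variable for each monomial, a device familiar from~\cite{bcw}. Write
\[\Phi(p)=c_0+\sum_\mu c_\mu\,\mu(p),\]
where $\mu$ runs through all non-constant monomials, up to a fixed degree, in the scalar coordinates $p^a$ of the window $p$. For each $\mu$ of degree at least two, fix a factorization $\mu=\nu p^a$. Choose a rational $\kappa>0$ so small that every $\kappa\mu$ is $\frac14$-Lipschitz on every ball $B(k,4)$, $k\in K$.

Consider sequences $Z_n=(z_n,(y_n^\mu)_\mu)\in\R^{N'}$. Put $R=r+1$ and $p=z[n]$. For a small rational $\eta>0$, put
\[t=\eta(Z_{n-R}+Z_{n+R})\]
in the two-sided case, and $t=\eta Z_{n+R}$ in the one-sided case. Denote the components of $t$ by $t^z$ and $t^\mu$, and impose for every $n$ the equations
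\begin{equation}\label{eq:quadratic}
\begin{aligned}
y^\mu_n&=\kappa p^a+t^\mu&&\text{if }\mu=p^a,\\
y^\mu_n&=y_n^\nu\,p^a+t^\mu&&\text{if }\mu=\nu p^a,\\
z_n&=c_0+\kappa^{-1}\textstyle\sum_\mu c_\mu y_n^\mu+t^z.
\end{aligned}
\end{equation}
They have the form $Z_n=Q(Z[n])+t$, where $Q$ has degree at most two and does not involve $Z_{n\pm R}$.

Substitute for the variables $y^\nu_n$ on the right-hand sides, in the order of increasing degree. This turns \eqref{eq:quadratic} into an equation
\begin{equation}\label{eq:solved}
Z_n=\Psi(p,t),
\end{equation}
where $\Psi$ is a polynomial map independent of $\eta$, and $\Psi(p,0)=(\Phi(p),(\kappa\mu(p))_\mu)$. The differences between the two sides of \eqref{eq:quadratic} and of \eqref{eq:solved} are related by a unipotent triangular matrix with polynomial entries. So the two systems have the same solutions, and equivalent linearizations along each solution.

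Extend $\phi$ by the coordinates $\kappa\mu(w^x[0])$, and use windows of radius $R$. For $\eta=0$, the right-hand side of \eqref{eq:solved} is a contracting model of $f$ with constants $\frac14$. It depends continuously on $\eta$ in the $C^1$ norm on compact sets. So it is a contracting model for all small $\eta$.

Fix such an $\eta>0$, and let $h$ be given by Proposition~\ref{pr:embedding}. Along each solution $h(x)$, the linearized equations take the form
\begin{equation}\label{eq:linear}
v_n=A_n\big((v_{n+j})_{|j|\le R}\big),\qquad\|A_n\|\le1/2.
\end{equation}
In the one-sided case only the indices $j\ge0$ occur.

\subsection{Hyperbolic sets}

\begin{proof}[Proof of Theorem~\ref{th:main}]
In the two-sided case, define a map of $\R^M$, $M=2RN'$, by
\[F(Z_{-R},\dots,Z_{R-1})=\big(Z_{-R+1},\dots,Z_{R-1},\ \eta^{-1}(Z_0-Q(Z[0]))-Z_{-R}\big).\]
The equation at $n=0$ can equally be solved for $Z_{-R}$. So $F$ has an inverse of degree at most two, and its Jacobian is $1$.

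The orbits of $F$ correspond bijectively to the solutions of \eqref{eq:quadratic}. Hence $x\mapsto(h(x)_{-R},\dots,h(x)_{R-1})$ is injective. It conjugates $f$ to the restriction of $F$ to a compact invariant set $\Lambda$.

Fix a point of $\Lambda$. Tangent vectors $\xi=(v_{-R},\dots,v_{R-1})$ at this point correspond bijectively to solutions $(v_n)_{n\in\Z}$ of \eqref{eq:linear}, bounded or not, and $DF$ acts by the shift. Let $E^s$ consist of the solutions that are bounded as $n\to+\infty$. Let $E^u$ consist of those that are bounded as $n\to-\infty$. Both families of subspaces are invariant.

Prescribe $v_{-R},\dots,v_{-1}$. By the contraction principle, the equations \eqref{eq:linear} with $n\ge0$ have exactly one bounded solution $(v_n)_{n\ge0}$. Hence $\dim E^s=RN'$. Similarly, prescribing $v_0,\dots,v_{R-1}$ and using the equations with $n<0$ gives $\dim E^u=RN'$. A solution bounded on $\Z$ satisfies $\sup|v_n|\le\frac12\sup|v_n|$, so it is zero. Thus $\R^M=E^s\oplus E^u$.

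For $\xi\in E^s$, put $m_k=\sup_{n\ge kR}|v_n|$. Then $m_k\le m_{k-1}/2$ for $k\ge0$. In particular, $m_{-1}$ is attained at one of the indices $-R,\dots,-1$, so $m_{-1}\le|\xi|$. It follows that
\[|DF^n\xi|\le2^{-\lfloor n/R\rfloor}|\xi|\qquad(n\ge0).\]
The same argument applies to $E^u$ and $F^{-1}$. So $\Lambda$ is hyperbolic.

The complexified splitting shows that $\Lambda$ is also hyperbolic for $F$ acting on $\C^M$. The remaining statements follow from Proposition~\ref{pr:classical}.
\end{proof}

\subsection{Expanding sets}

\begin{proof}[Proof of Theorem~\ref{th:onesided}]
An expanding set is positively expansive. Conversely, in the one-sided case put
\[F(Z_0,\dots,Z_{R-1})=\big(Z_1,\dots,Z_{R-1},\ \eta^{-1}(Z_0-Q(Z[0]))\big).\]
As above, $f$ is conjugate to the restriction of $F$ to a compact set $\Lambda$.

Regard $F$ as a map of $\C^M$, $M=RN'$. A real matrix has the same operator norm for the real and for the complex maximum norm. So \eqref{eq:linear} gives $|v_0|\le\frac12\max_{1\le j\le R}|v_j|$ for complex solutions as well. Put $\lambda=2^{1/R}$ and $\|\xi\|=\max_{0\le j<R}\lambda^{-j}|v_j|$. Then $|v_0|\le\max_{1\le j\le R}\lambda^{-j}|v_j|$, and therefore
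\[\|DF\,\xi\|=\lambda\max_{1\le j\le R}\lambda^{-j}|v_j|\ge\lambda\|\xi\|.\]

Let $F_\tau(q)=F(q)+\tau(q_1^2,\dots,q_M^2)$. The resultant of the quadratic parts of the coordinates of $F_\tau$ is a non-zero polynomial in $\tau$. So $F_\tau$ extends to an endomorphism of $\CP^M$ of degree two for all small $\tau\ne0$.

We use the norm $\|\cdot\|$ from now on. Choose $\rho$ small, and then $\tau$ small. On every ball $B(q,\rho)$, $q\in\Lambda$, the map $F_\tau$ expands distances by a factor $\lambda'>1$, and its image contains $B(Fq,\rho)$. Denote the inverse branch by $G_q$. The operator $u\mapsto(q\mapsto G_q(u(Fq)))$ is a contraction on the continuous maps $u:\Lambda\to\C^M$ within $\rho$ of the inclusion. Its fixed point satisfies $F_\tau\circ u=u\circ F$. It is injective when $2\rho$ is less than an expansivity constant of $F|_\Lambda$. So $u(\Lambda)$ is an expanding set of $F_\tau$ conjugate to $f$. Rename these as $\Lambda$ and $F$.

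If $\Lambda$ is a repeller, then the local inverse branch of $F$ at $q\in\Lambda$ maps the points of $\Lambda$ near $Fq$ into $\Lambda$. So $F|_\Lambda$ is open.

Conversely, suppose that $F|_\Lambda$ is open. By compactness, these branches map $\Lambda$ into $\Lambda$ on balls of a uniform radius. Let $p$ be close to $\Lambda$, and pull back a point of $\Lambda$ nearest to $Fp$. We get $\dist(Fp,\Lambda)\ge\lambda''\dist(p,\Lambda)$ for a constant $\lambda''>1$. So every point outside $\Lambda$ leaves a fixed neighborhood of $\Lambda$.
\end{proof}

\subsection{Basic sets}

\begin{proof}[Proof of Theorem~\ref{th:axiomA}]
A basic set is transitive, hyperbolic and locally maximal, which gives one implication.

For the other, take $F$ and $\Lambda$ from Theorem~\ref{th:main}. Let $V$ be a compact neighborhood of $\Lambda$ in which $\Lambda$ is the maximal invariant set. Since $F$ preserves orientation, the isotopy extension theorem gives a smooth family of diffeomorphisms $F_t$ of $S^M$, $t\in\R$, such that $F_t=F$ on $V$ for $|t|\le1$, and $F_t$ is the identity for $|t|\ge2$. Choose smooth non-negative functions as follows:
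\begin{itemize}
\item $b$ on $S^M$, equal to $0$ near $\Lambda$ and to $1$ outside $V$;
\item $\chi$ on $\R$, equal to $1$ on $[-1,1]$ and to $0$ for $|t|\ge2$;
\item $q$ on $\R$, equal to $t^2$ on $[-\frac12,\frac12]$, at least $\frac14$ elsewhere, and equal to $1$ for $|t|\ge2$.
\end{itemize}
Define
\[G(z,t)=(F_{t'}(z),t'),\qquad t'=t+\kappa\big(q(t)-a^2+\chi(t)b(z)\big).\]
Here $0<\kappa<1$ is so small that $\partial t'/\partial t>0$, and $0<a<\frac14$ satisfies $\kappa(1-a^2)>2a$. Then $G$ is a diffeomorphism of $S^M\times\R$, and it is a translation in $t$ near both ends. In the polar coordinates $e^{-|t|}z$ it extends to $S^{M+1}$, with a hyperbolic source and a hyperbolic sink at the poles.

We have $t'>t$ for $|t|>a$. So $\{t\ge c\}$ is a trapping region whenever $|c|>a$. Hence every chain recurrent orbit other than the poles stays in $\{|t|\le a\}$. If $|t|\le a$ and $z\notin V$, then $t'>a$. So the first coordinate of such an orbit stays in $V$, and thus in $\Lambda$.

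Near $\Lambda\times[-a,a]$, the map $G$ is the product of $F$ and $t\mapsto t+\kappa(t^2-a^2)$. The second factor has hyperbolic fixed points $\pm a$ and no other recurrence. The restriction of a homeomorphism to its chain recurrent set is chain recurrent. Therefore the chain recurrent set of $G$ consists of the poles and $\Lambda\times\{-a,a\}$.

This set is hyperbolic. By~\cite{fs}, $G$ satisfies Axiom~A and has no cycles, and $\Lambda\times\{a\}$ is one of its basic sets.
\end{proof}

\section{Flows}\label{s:flows}

Nearby orbits of a flow drift apart in time, and the drift accumulates over a long window. The local rule must therefore be nearly insensitive to reparametrization. We also need to store the window in finitely many variables of a differential equation. In this section $|\cdot|$ is the Euclidean norm and $\|\cdot\|$ is the supremum norm. We fix an expansive flow without fixed points.

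\subsection{Coordinates}

\begin{lemma}\label{l:coordinates}
After a time change, there is a continuous map $\phi:\X\to\R^N$ with the following properties. The curves $c_x(t)=\phi(x\cdot t)$ are smooth and have unit speed, and all their derivatives depend continuously on $x$. For every $a>0$ there is $\delta>0$ such that
\begin{equation}\label{eq:E}
\|c_x-c_y\circ\beta\|\le10\delta,\quad\beta(0)=0\quad\Longrightarrow\quad y=x\cdot s\text{ with }|s|\le a,
\end{equation}
for every continuous $\beta:\R\to\R$.
\end{lemma}

\begin{proof}
Consider the functions on $\X$ that have continuous derivatives of all orders along the flow. They form a flow-invariant subspace of $C(\X)$, which is dense, as one sees by averaging along orbits. If all of them had derivative zero at some point, that point would be fixed. So finitely many of them give a map $\phi$ with $c_x'\ne0$ everywhere.

By compactness, there is $a_0>0$ such that $c_x(s)\ne c_x(0)$ for $0<|s|\le a_0$ and all $x$. Let $e$ correspond to $a_0$ in the definition of expansivity. Add coordinates to $\phi$ so that it separates points at distance at least $e$.

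For small $\delta$, the hypothesis of \eqref{eq:E} gives $y=x\cdot s$ with $|s|<a_0$. Then $|c_x(s)-c_x(0)|\le10\delta$ forces $|s|\le a$, if $\delta$ is small enough. Finally, pass to the parametrization by arc length.
\end{proof}

The curves $c_x$ have uniformly bounded curvature. Hence there is $\rho>0$ such that every $p\in B(\phi(x),\rho)$ can be written as
\[p=c_x(s)+u,\qquad u\perp c_x'(s),\]
for exactly one $s\in[-4\rho,4\rho]$. We may assume that $c_x(s)$ is the point of this arc nearest to $p$, that $|s|\le2|p-\phi(x)|$, and that the gradient of $s$ has norm at most $2$. Define a vector field on this ball by
\[W_x(p)=c_x'(s)-u.\]
It depends continuously on $x$ in the $C^2$ topology. For $|s|\le\rho$, the fields $W_{x\cdot s}$ and $W_x$ agree on their common domain.

Fix $\delta<\rho/100$ such that \eqref{eq:E} holds with $a=\rho/2$. The letter $C$ will denote constants depending only on $\phi$, $\rho$ and $\delta$. Let $\eps>0$ be small compared with them.

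\begin{lemma}\label{l:uniform}
There is $r>0$ with the following property. If $\beta$ is continuous, $\beta(0)=0$, and $|c_x(t)-c_y(\beta(t))|\le10\delta$ for $|t|\le r$, then $W_x$ and $W_y$ are $\eps$-close in the $C^1$ norm on $B(\phi(x),\rho/2)$.
\end{lemma}

\begin{proof}
Replace $\beta(t)$ by the parameter of the nearby foot of the perpendicular from $c_x(t)$ to $c_y$. The new function is $2$-Lipschitz, satisfies the same inequality, and has $|\beta(0)|\le20\delta$.

If the lemma were false, a limit of counterexamples as $r\to\infty$ would give $x,y,\beta$ with $\|c_x-c_y\circ\beta\|\le10\delta$ and $W_x\ne W_y$ on $B(\phi(x),\rho/2)$. Apply \eqref{eq:E} to $x$ and $y\cdot\beta(0)$. We get $y=x\cdot s$ with $|s|\le\rho$, which is a contradiction.
\end{proof}

\subsection{The local rule}

We consider continuous curves $\gamma:\R\to\R^N$ with values within $\rho$ of $\phi(\X)$. Put $\Delta=\operatorname{diam}\phi(\X)+\rho$ and $T=2r\Delta/\delta$. Define a Fr\'echet distance with a penalty term,
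\[\dev(\gamma,y)=\inf_\beta\ \sup_{t\in\R}\Big(|\gamma(t)-c_y(\beta(t))|-\frac{\delta|t|}{2r}\Big),\]
where $\beta$ is continuous and $\beta(0)=0$. The term $t=0$ is non-negative, and the terms with $|t|\ge T$ are non-positive. So $\dev(\gamma,y)$ depends only on $\gamma|_{[-T,T]}$, and is $1$-Lipschitz in it.

Let $\theta(0)=0$ and $\Lip\theta\le\frac12$. Replacing $\gamma$ by $\gamma\circ(\mathrm{id}+\theta)$ changes only the penalty, and changes it by at most $2\Delta\Lip\theta$ on the relevant range $|t|\le2T$. Therefore
\begin{equation}\label{eq:dev}
|\dev(\tilde\gamma,y)-\dev(\gamma,y)|\le2\Delta\Lip\theta+\max_{|t|\le T}|\tilde\gamma(t)-\gamma(t+\theta(t))|.
\end{equation}
The constant here does not depend on $r$.

We say that $\gamma$ \emph{follows} $x$ if $|\gamma(t)-c_x(\alpha(t))|<\delta$ for $|t|\le T$, for some function $\alpha$ with $\alpha(0)=0$ and all difference quotients in $[\frac12,2]$. This is an open condition on $\gamma$. For a curve that follows some point, define $G(\gamma)\in\R^N$ by
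\[G^i(\gamma)=\inf\Big\{W_y^i(\gamma(0))+\frac{2\eps}{\delta}\dev(\gamma,y)\;:\;\dev(\gamma,y)\le4\delta\Big\}.\]

\begin{lemma}\label{l:rule}
Put $g_x(\gamma)=G(\gamma)-W_x(\gamma(0))$. Suppose that $\gamma$ and $\tilde\gamma$ follow $x$ and are within $\delta$ of each other on $[-T,T]$. Then $|g_x(\gamma)|\le C\eps$, and for every $\theta$ as above,
\[|g_x(\tilde\gamma)-g_x(\gamma)|\le C\eps\Big(\Lip\theta+\max_{|t|\le T}|\tilde\gamma(t)-\gamma(t+\theta(t))|\Big).\]
\end{lemma}

\begin{proof}
If $\dev(\gamma,y)\le4\delta$, then $|\gamma(t)-c_y(\beta(t))|\le6\delta$ for $|t|\le2r$ and some $\beta$. Lemma~\ref{l:uniform}, applied to $\beta\circ\alpha^{-1}$, shows that $W_y$ is $\eps$-close to $W_x$ in $C^1$. Since $\dev(\gamma,x)<\delta$, we get $-\eps\le g^i_x(\gamma)\le2\eps$. It also follows that the points $y$ with $\dev(\gamma,y)>2\delta$ do not affect the infimum. The same holds for $\tilde\gamma$.

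So both infima can be taken over the set $\{y:\dev(\gamma,y)\le3\delta\}$. For each $y$ in this set, the function
\[\gamma\mapsto(W^i_y-W^i_x)(\gamma(0))+\frac{2\eps}{\delta}\dev(\gamma,y)\]
satisfies the required inequality, by \eqref{eq:dev}. Hence so does the infimum.
\end{proof}

\subsection{The vector field}

Let $m$ be a large integer, and put $\ell=2T/m$. For $p=(p_j)_{|j|\le m}$, let $Pp$ be the polygonal curve with $Pp(j\ell)=p_j$ that is constant for $t\ge2T$ and for $t\le-2T$. The function $G\circ P$ is locally Lipschitz on an open subset of $(\R^N)^{2m+1}$. Let $H$ be its convolution with a narrow bump function.

We store the window by the ``linear chain trick'' of the theory of delay equations~\cite{macdonald}. Choose a large $b$ such that $b\ell$ is an integer. On the space of tuples $q=(q_i)_{|i|\le mb\ell}$, $q_i\in\R^N$, consider the smooth vector field $V$ given by
\begin{equation}\label{eq:ode}
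\begin{aligned}
q_0'&=H\big((q_{jb\ell})_{|j|\le m}\big),\\
q_i'&=b(q_i-q_{i-1})&&(i>0),\\
q_i'&=b(q_{i+1}-q_i)&&(i<0).
\end{aligned}
\end{equation}
Let $q_0=\gamma$ be a continuous function of at most linear growth. Then the equations with $i\ne0$ have exactly one solution of at most linear growth, namely
\[q_i(t)=\E\,\gamma(t+\tau_i).\]
Here $\tau_i$ is $\operatorname{sign}(i)$ times a sum of $|i|$ independent exponential random variables with mean $1/b$. The variable $\tau_{jb\ell}$ has mean $j\ell$ and variance at most $2T/b$.

Put $S\gamma=(\E\,\gamma(\tau_{jb\ell}))_{|j|\le m}$ and $\gamma_t=\gamma(t+\cdot)$. The bounded trajectories of $V$ correspond to the bounded curves satisfying
\begin{equation}\label{eq:delay}
\gamma'(t)=H(S\gamma_t).
\end{equation}

Fix a constant $C_0$, depending only on $\phi$, which is specified in the next subsection. We say that $\gamma$ is \emph{regular at $x$} if $\|\gamma'\|\le2$, $\Lip\gamma'\le C_0$, and $\|\gamma-c_x\circ\alpha\|\le\delta/2$ for some $\alpha$ as above. Put
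\[\hat g_x(\gamma)=H(S\gamma)-W_x(\gamma(0)).\]

\begin{lemma}\label{l:smooth}
The numbers $m,b$ and the bump function can be chosen so that the following holds. If $\gamma$ is regular at $x$, then $|\hat g_x(\gamma)|\le C\eps$ and
\[\big|D\hat g_x(\gamma)[v+\theta\gamma']\big|\le C\eps\,(\|v\|+\Lip\theta)\]
for every bounded continuous $v$ and every Lipschitz $\theta$ with $\theta(0)=0$.
\end{lemma}

\begin{proof}
Choose $\ell$ small, then $b$ large and the bump function narrow. Every point $p$ that contributes to the convolution at $S\gamma$ then satisfies $|p_j-\gamma(j\ell)|\le\ell^2$. So the curve $Pp$ follows $x$, and $|(Pp)'-\gamma'|\le C\ell$ on $[-2T,2T]$.

Near $S\gamma$, the function $H$ is the sum of the convolutions of $g_x\circ P$ and of $W_x(p_0)$. The second summand can be made $\eps$-close to $W_x(p_0)$ in $C^1$, uniformly in $x$. Since $\|PSv\|\le\|v\|$, Lemma~\ref{l:rule} gives the bound on $\hat g_x$ and on its derivative in the direction $v$.

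For the direction $\theta\gamma'$, assume that $\Lip\theta\le1$, and put $\xi=S(\theta\gamma')$. Then $\xi_0=0$, so the terms with $W_x$ do not contribute. The function $\theta\gamma'$ has Lipschitz constant at most $2+C_0|t|$ near $t$. Hence, for suitable $\ell$ and $b$, we have $|P\xi-\theta\gamma'|\le1$ on $[-T,T]$, uniformly in $\gamma$ and $\theta$.

On the same interval,
\[Pp(t+\nu\theta(t))=Pp(t)+\nu\theta(t)\gamma'(t)+O(|\nu|T\ell)+O(\nu^2T^2).\]
So, if $T\ell$ is small, then $P(p+\nu\xi)$ is within $2|\nu|$ of $Pp\circ(\mathrm{id}+\nu\theta)$ on $[-T,T]$, for all small $\nu$. By Lemma~\ref{l:rule}, the difference quotients of $g_x\circ P$ at $p$ in the direction $\xi$ are at most $C\eps$ for small $\nu$. Averaging over $p$ finishes the proof.
\end{proof}

\subsection{Orbit equivalence}

Fix $x$, and write $c=c_x$. We look for a solution of \eqref{eq:delay} in the form
\[\gamma(t(s))=c(s)+u(s),\qquad u(s)\perp c'(s),\qquad t(0)=0.\]
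Put $\sigma=dt/ds$. Denote by $(\cdot)^\perp$ the component normal to $c'(s)$, and let $\nabla u=(u')^\perp$.

Let $\mathcal B$ be the set of $1$-Lipschitz functions $g:\R\to\R^N$ with $\|g\|\le\eps_1$. Here $\eps_1\le\delta/4$ is a small constant depending only on $\phi$ and $\delta$. The set $\mathcal B$ is convex, and complete in the supremum norm. For $g\in\mathcal B$, the equation
\[\gamma'(t(s))=c'(s)-u(s)+g(s)\]
splits into its tangential and normal components:
\begin{equation}\label{eq:usigma}
\sigma=\frac{1-\langle u,c''\rangle}{1+\langle g,c'\rangle},\qquad\nabla u+u=(1-\sigma)u+\sigma g^\perp.
\end{equation}

The inverse of $\nabla+1$ on bounded normal fields has norm at most $1$. The derivative of the last right-hand side with respect to $u$ is $O(\eps_1)$. So \eqref{eq:usigma} has a unique solution with $\|u\|\le2\eps_1$, and it satisfies $\|u\|\le2\|g\|$. By the implicit function theorem, $(u,\sigma)$ depends differentiably on $g$, with derivative at most $C$ in the supremum norms.

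For small $\eps_1$, the resulting curve $\gamma$ satisfies $\|\gamma'\|\le2$, and $\Lip\gamma'$ is bounded by a constant depending only on $\phi$. We take this constant as $C_0$. Thus $\gamma_{t(s)}$ is regular at $x\cdot s$ for every $s$. Define
\[\mathcal Tg(s)=\hat g_{x\cdot s}(\gamma_{t(s)}).\]
Since $W_{x\cdot s}(c(s)+u)=c'(s)-u$, a fixed point of $\mathcal T$ gives a solution of \eqref{eq:delay}.

By Lemma~\ref{l:smooth}, $\|\mathcal Tg\|\le C\eps$. The field $W_{x\cdot s}$ is locally independent of $s$, and the derivative of $\gamma_{t(s)}$ with respect to $s$ is bounded by $4$. So $\Lip\mathcal Tg\le C\eps$. Hence $\mathcal T$ preserves $\mathcal B$ if $\eps$ is small.

Now vary $g$ along a segment in $\mathcal B$, and denote derivatives along the segment by dots. We have $\gamma_{t(s)}(\tau)=c(s_1)+u(s_1)$, where $s_1$ is defined by $\int_s^{s_1}\sigma=\tau$. The derivative of this value is
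\[\dot u(s_1)-\gamma_{t(s)}'(\tau)\int_s^{s_1}\dot\sigma.\]
As a function of $\tau$, it has the form $v+\theta\gamma'_{t(s)}$, with $\theta(0)=0$ and $\|v\|+\Lip\theta\le C\|\dot g\|$. By Lemma~\ref{l:smooth}, $\mathcal T$ is $C\eps$-Lipschitz. So it has a unique fixed point.

Let $\gamma^x$ and $t_x$ be the corresponding curve and time function. Let $h(x)$ be the position at time $0$ of the associated trajectory of $V$. By uniqueness, $h(x\cdot s)$ is the position of this trajectory at time $t_x(s)$.

The map $h$ is continuous. Indeed, if $x_n\to x$, then the corresponding functions $g,u,\sigma$ are uniformly bounded and uniformly Lipschitz. Every locally uniform limit of them satisfies \eqref{eq:usigma} and the fixed point equation for $x$, and so equals the solution for $x$.

The map $h$ is injective. If $h(x)=h(y)$, then $\gamma^x=\gamma^y$, and so $\|c_x-c_y\circ t_y^{-1}\circ t_x\|\le\delta$. By \eqref{eq:E}, $y=x\cdot s$ with $|s|\le\rho/2$. Then $c(0)+u(0)=c(s)+u(s)$, and uniqueness of normal coordinates gives $s=0$.

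Thus $h$ is an orbit equivalence onto a compact invariant set $\Lambda$ of $V$. The field $V$ has no zeros on $\Lambda$. Along the trajectories in $\Lambda$ we have $\gamma'=c'+O(\eps)$ and $\sigma=1+O(\eps)$, with implied constants at most $C$.

\subsection{Hyperbolicity}

We use two classical facts.
\begin{itemize}
\item Suppose that a linear equation $\xi'=A(t)\xi$ on $\R$ has bounded continuous coefficients, and that $\xi'=A\xi+k$ has a unique bounded solution for every bounded continuous $k$. Then the equation has an exponential dichotomy. Its constants depend only on $\|A\|$ and on the norm of the solution operator~\cite{coppel}.
\item A compact invariant set without zeros is hyperbolic if the linearized flow modulo the vector field is uniformly hyperbolic over it~\cite{doering}.
\end{itemize}

\begin{proof}[Proof of Theorem~\ref{th:flows}]
Fix a trajectory $q(t)$ in $\Lambda$, with $q_0=\gamma$, and regard $c',c''$ as functions of $t$. The vectors $\xi$ with $\xi_0\perp c'$ form a complement to $V$. By the two facts above, it is enough to show the following. For every bounded continuous $k$, the equation
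\begin{equation}\label{eq:perron}
\xi'=DV(q)\xi+\kappa V(q)+k,\qquad\xi_0\perp c',
\end{equation}
has a unique bounded solution $(\xi,\kappa)$, where $\kappa$ is a scalar function, and the bound is uniform over the trajectories.

Put $v=\xi_0$ and $\Theta(t)=\int_0^t\kappa$. The function $\xi-\Theta V(q)$ grows at most linearly, and it solves the linearization of \eqref{eq:ode} with the inhomogeneous term $k$. So the components of \eqref{eq:perron} with $i\ne0$ are equivalent to
\[\xi_i(t)=\E\big[v(t+\tau_i)+\theta_t(\tau_i)\gamma'(t+\tau_i)\big]+k_i^*(t).\]
Here $\theta_t(\tau)=\Theta(t)-\Theta(t+\tau)$, and $k^*$ is the image of $k$ under a fixed bounded linear operator. In particular, $\xi$ is determined by $(v,\kappa)$, and is bounded when they are.

We have $\theta_t(0)=0$ and $\Lip\theta_t\le\|\kappa\|$. Also, the derivative of $W_{x\cdot s}$ at $\gamma(t)$ in a normal direction $v$ is $-v$. By Lemma~\ref{l:smooth}, the component $i=0$ of \eqref{eq:perron} becomes
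\[v'=-v+\kappa c'+\mathcal E(v,\kappa)+\tilde k.\]
Here $\mathcal E$ is linear, $\|\mathcal E(v,\kappa)\|\le C\eps(\|v\|+\|\kappa\|)$, and $\tilde k$ depends boundedly and linearly on $k$.

Take the normal and tangential components, using $\langle v',c'\rangle=-\langle v,c''\rangle/\sigma$. Up to a linear perturbation of norm at most $C\eps$, we obtain
\[(v')^\perp+v=\tilde k^\perp,\qquad\kappa=-\langle v,c''\rangle-\langle\tilde k,c'\rangle.\]
This triangular system has a unique bounded solution for any bounded right-hand sides, and its solution operator has norm at most $C$. For small $\eps$, the perturbed system is solved uniquely by a Neumann series, with a uniform bound. Hence $\Lambda$ is hyperbolic.

Finally, approximate $V$ by a polynomial vector field in the $C^1$ norm on a compact neighborhood of $\Lambda$. By structural stability of hyperbolic sets~\cite{fh}, the new field has a hyperbolic set orbit equivalent to $\Lambda$.
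\end{proof}

\section{Examples and applications}

\subsection{Systems without shadowing}

A pseudo-Anosov homeomorphism of a closed surface of genus at least two is expansive. By Theorem~\ref{th:main}, the whole surface, with its singular points, is a hyperbolic set of a quadratic automorphism. This needs no assumption on orientability of the foliations or on the action on homology.

The theorem also transfers smooth arguments to arbitrary expansive systems. Recall that a homeomorphism is \emph{finitely presented} if it is an expansive factor of a shift of finite type~\cite{fried87}. The following argument is standard for hyperbolic sets; compare~\cite{fisher}.

\begin{corollary}
Every expansive homeomorphism of a compact metric space is a subsystem of a finitely presented one.
\end{corollary}

\begin{proof}
Realize it as a hyperbolic set $\Lambda$ of $F$. Let $L$ be a Lipschitz constant of $F|_\Lambda$, and let $A\subset\Lambda$ be a finite $\delta$-dense set. The $(1+L)\delta$-pseudo-orbits in $A$ form a shift of finite type. For small $\delta$, Proposition~\ref{pr:classical} assigns to each of them a unique nearby orbit of $F$. By uniqueness and compactness, this assignment is continuous and equivariant. Its image is expansive and contains $\Lambda$.
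\end{proof}

We do not know whether every expansive homeomorphism is a subsystem of a Smale space.

\subsection{Iterated monodromy groups}

A contracting self-similar group is \emph{regular} if its groupoid of germs on the boundary of the tree has trivial isotropy groups. These groups are, up to equivalence, the iterated monodromy groups of locally expanding coverings of compact metric spaces; see~\cite[Theorem~2.19]{nek:conformal}. Such a covering is open and positively expansive. So Theorem~\ref{th:onesided} gives the following.

\begin{corollary}
Every regular contracting self-similar group is equivalent to the iterated monodromy group of a repeller of a quadratic endomorphism of some $\CP^M$.
\end{corollary}

\subsection{Hyperbolic groups}

Let $\Gamma$ be a non-elementary torsion-free hyperbolic group, and let $\partial^2\Gamma$ be the set of pairs of distinct points of its boundary. By~\cite[Section~8.3]{gromov} and~\cite{mineyev}, there is a proper metric on $\partial^2\Gamma\times\R$ and a proper cocompact isometric action of $\Gamma$ on this space. The action covers the diagonal action on $\partial^2\Gamma$ and commutes with the translations of $\R$. Each line $\{(\xi,\eta)\}\times\R$ is a quasi-geodesic from $\xi$ to $\eta$, with uniform constants. The translations induce the \emph{geodesic flow} on the compact quotient.

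\begin{corollary}\label{cor:groups}
The geodesic flow of $\Gamma$ is orbit equivalent to a locally maximal hyperbolic set of a polynomial vector field.
\end{corollary}

\begin{proof}
The action is free and proper, so the flow has no fixed points. Two orbits that stay sufficiently close, after a reparametrization, lift to lines that stay close. These lines have the same endpoints in the same order, so they coincide. By cocompactness, nearby points on one line differ by a small time shift. Hence the flow is expansive, and Theorem~\ref{th:flows} applies.

A hyperbolic set with local product structure is locally maximal~\cite{fh}, so it remains to check this structure. Let $x=(\xi,\eta,t)$ and $y=(\xi',\eta',t')$ be nearby points in a fixed compact set, and put $z=(\xi',\eta,t)$. We claim that the forward orbit of $x$ stays uniformly close to the line of $z$ as $d(x,y)\to0$.

Otherwise there are $x_n,y_n,z_n$ with $d(x_n,y_n)\to0$, and times $s_n\to+\infty$, such that $x_n\cdot s_n$ stays a definite distance away from the line of $z_n$. Translate $x_n\cdot s_n$ into a compact set by elements of $\Gamma$. The two translated lines have the same forward endpoint. Their backward endpoints have a common limit along a subsequence, since both lines pass through one bounded set that escapes to infinity. So they converge to the same line, which is a contradiction.

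The same argument applies to the backward orbit of $y$. This is the local product structure, and it is preserved by orbit equivalence.
\end{proof}

\end{document}
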